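# A positive proportion of the reductions of an elliptic curve are cyclic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve without complex multiplication whose 2-torsion is not all rational. We prove that $E(\mathbb F_p)$ is cyclic for a positive proportion of primes $p$, bounded below by an absolute constant. The proof uses the recent quasi-Riemann hypothesis for Dedekind zeta functions, but not GRH. The method also gives four results that are new even under GRH. They concern the error term in Serre's cyclicity theorem, primitive points, Frobenius fields, and squarefree Frobenius traces.

## 1. Introduction

Throughout, $E$ is a non-CM elliptic curve. Except in Theorem 3, it is defined over $\mathbb Q$ and has conductor $N$. The letter $\ell$ denotes a prime, $p$ a prime of good reduction, and $a_p$ the Frobenius trace. Put $K_n=\mathbb Q(E[n])$ and $G_n=\operatorname{Gal}(K_n/\mathbb Q)$.

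For $1/2\le\theta<1$, consider the statement

> $Z(\theta)$: no Dedekind zeta function vanishes in $\operatorname{Re}s>\theta$.

Thus $Z(1/2)$ is GRH. Building on [OA], Cureton and Thorner [CT, Theorem 1.1] proved $Z(31/32)$, with a Lean formalization, and Liu [Li1] proved $Z(0.8749)$. Both are 2026 preprints, which we use as black boxes. "Unconditional" below means relying on them. We do not use the proof of GRH for Dirichlet $L$-functions announced in [Li2]; the fields we need are non-abelian.

### Cyclicity

Let $\operatorname{cyc}(x)$ count the $p\le x$ for which $E(\mathbb F_p)$ is cyclic. If $K_2=\mathbb Q$, no odd $p$ qualifies. Otherwise a positive proportion is expected, a question going back to Borosh, Moreno and Porta [BMP]. The best previous results I know are these.

* Under GRH, Serre [S2] proved $\operatorname{cyc}(x)\sim c_E\pi(x)$, where $c_E=\sum_n\mu(n)/|G_n|$. Cojocaru and Murty [CM] obtained the error term $O_E(x^{5/6}(\log x)^{2/3})$.
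* Cojocaru [Co] proved the asymptotic under $Z(3/4)$, which is stronger than the results of [CT] and [Li1].
* Unconditionally, Gupta and Murty [GM2] proved $\operatorname{cyc}(x)\gg_E x/(\log x)^2$ when $K_2\ne\mathbb Q$.

The CM case was settled by Murty [Mu]. We settle the positive proportion problem in the non-CM case.

**Theorem 1** (unconditional). *There is an absolute constant $\kappa>0$ such that every non-CM curve $E/\mathbb Q$ with $K_2\neq\mathbb Q$ satisfies*
$$\liminf_{x\to\infty}\frac{\operatorname{cyc}(x)}{\pi(x)}\ge\kappa .$$

**Theorem 2.**

(a) *If $Z(\theta)$ holds with $5/6\le\theta<1$, then*
$$c_E-\log\frac1{6(1-\theta)}\le\liminf_{x\to\infty}\frac{\operatorname{cyc}(x)}{\pi(x)}\le\limsup_{x\to\infty}\frac{\operatorname{cyc}(x)}{\pi(x)}\le c_E .$$
*In particular, $Z(5/6)$ implies Serre's asymptotic.*

(b) *Under GRH, $\operatorname{cyc}(x)=c_E\operatorname{Li}(x)+O_{E,\varepsilon}(x^{3/4+\varepsilon})$.*

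By [Li1], the lower density is therefore at least $c_E-\log(4/3)$. This exceeds $1/2$ when $c_E$ has its generic value $0.8137\ldots$. We do not prove the full asymptotic unconditionally, since $0.8749>5/6$.

### Further results

Let $E$ be defined over a number field $K$, and let $\Gamma\subset E(K)$ be free of rank $r$. Let $i_{\mathfrak p}$ be the index of the reduction of $\Gamma$ in $E(\mathbb F_{\mathfrak p})$. Let $\delta_z$ be the density of the $\mathfrak p$ for which $i_{\mathfrak p}$ has no prime factor $\le z$. The elliptic analogue of Artin's conjecture [LT2, GM1] predicts that $i_{\mathfrak p}=1$ on a set of density $\lim_z\delta_z$.

For $K=\mathbb Q$, Gupta and Murty [GM1] proved this under GRH when $r\ge18$. Akbary, Ghioca and Murty [AGM] treated a closely related problem for $r\ge11$, assuming Artin's holomorphy conjecture as well.

**Theorem 3.** *Assume $Z(\theta)$ and $r>2(1+\theta)/(1-\theta)$. Then the primes with $i_{\mathfrak p}=1$ have density $\lim_z\delta_z$. This holds for $r\ge7$ under GRH, and unconditionally for $r\ge30$.*

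For an imaginary quadratic field $k$, let $P_k(x)$ count the $p\le x$ with $\mathbb Q(\sqrt{a_p^2-4p})=k$. Lang and Trotter [LT1] predict $P_k(x)\asymp\sqrt x/\log x$. The previous upper bounds (see [Wa]) are $x^{4/5}(\log x)^{-3/5}$ under GRH [Zy], and $x\log\log x/(\log x)^2$ unconditionally [TZ].

**Theorem 4.** *Under $Z(\theta)$ we have $P_k(x)\ll_{E,k,\theta}x^{(1+\theta)/2}(\log x)^{-1/2}$. The exponent is $3/4$ under GRH, and less than $15/16$ unconditionally.*

Akhtari, David, Hahn and Thompson [ADHT] conjectured that $f(a_p,p)$ is squarefree with the density predicted by the local conditions, for every squarefree polynomial $f$. They proved the upper bound. The only asymptotic for a fixed non-CM curve recorded there, Cojocaru's for $p+1-a_p$, assumes GRH, Artin holomorphy and pair correlation. We prove the case of the trace under GRH alone.

**Theorem 5.** *Under GRH, the primes with $a_p$ squarefree have density $\lim_z s_z$, where $s_z$ is the density of the $p$ such that $\ell^2\nmid a_p$ for all $\ell\le z$.*

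### Method

Bucur, Fité and Kedlaya [BFK], extending [CPS], replace a condition on Frobenius by a sign condition on a virtual character. They compute the multiplicity of the trivial representation in it and sum it over primes with Bach's kernel [Ba]. The error is governed by the degree of the character rather than by the size of the group.

We use Bach's kernel as they do, and our counting resembles theirs when phrased with the virtual characters $m-\operatorname{Fix}_X$, where $X$ is a finite Galois set. We choose $X$ so that this character is nonpositive at every prime we wish to discard. The trivial multiplicity is then read off from an orbit count. Only Dedekind zeta functions occur, so $Z(\theta)$ applies and no holomorphy conjecture is needed. Related uses of auxiliary class functions appear in [S3], [MMS] and [Be].

For cyclicity we add two ingredients. The first is a bound from class polynomials, which lowers the point at which large torsion becomes negligible from $x^{1/4}$ to $x^{1/6}$. The second is a sieve applied to $p-1$, as in [GM2].

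## 2. Counting primes with permutation characters

Write $\Delta_F$ for the absolute value of the discriminant of a number field $F$, and $\operatorname{rd}F=\Delta_F^{1/[F:\mathbb Q]}$. We use two facts about a Galois extension $L/F$ with group $G$. First, by [S3, §1],
$$\operatorname{rd}L\le |G|\cdot\operatorname{rd}F\cdot\prod\ell, \tag{1}$$
where the product is over the rational primes lying below primes that ramify in $L/F$. Second, under GRH, the number of unramified primes of $F$ of norm $\le x$ with Frobenius in a conjugation-stable set $\mathcal C\subset G$ is
$$\frac{|\mathcal C|}{|G|}\Big(\operatorname{Li}(x)+O\big([L:\mathbb Q]\sqrt x\,\log(x\operatorname{rd}L)\big)\Big). \tag{2}$$
This is the Lagarias–Odlyzko theorem [S3, Théorème 4].

**Lemma 6.** *Assume $Z(\theta)$. For $x\ge2$, the number of prime ideals of $F$ of norm $\le x$ is*
$$\ll\frac{x+x^\theta\log\Delta_F}{\log x},$$
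*with an absolute implied constant.*

*Proof.* Put $n=[F:\mathbb Q]$, $a=1/4$ and $\mathcal L=n+\log\Delta_F$. Minkowski's bound gives $\mathcal L\ll1+\log\Delta_F$. Bach's kernel gives
$$I(x):=\sum_{N\mathfrak a\le x}\Lambda(\mathfrak a)\Big(\frac{N\mathfrak a}x\Big)^a\log\frac x{N\mathfrak a}
=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_F'}{\zeta_F}(s)\frac{x^s}{(s+a)^2}\,ds .$$
Shift the contour to the left, as in [Ba, §4] and [BFK, §3]. This step needs no hypothesis on the zeros, and gives
$$I(x)=\frac x{(1+a)^2}-\sum_\rho\frac{x^\rho}{(\rho+a)^2}-x^{-a}\Big(\frac{\zeta_F'}{\zeta_F}(-a)\log x+\Big(\frac{\zeta_F'}{\zeta_F}\Big)'(-a)\Big).$$

The trivial zeros lie at nonpositive integers and have multiplicity at most $n$, so they contribute $O(n)$. There are $O(\log\Delta_F+n\log(|t|+2))$ nontrivial zeros with $|\operatorname{Im}\rho-t|\le1$ [IK, Proposition 5.7]. By $Z(\theta)$, the nontrivial zeros therefore contribute $O(x^\theta\mathcal L)$. The functional equation expresses the two values at $-a$ through values at $1+a$, gamma factors and $\log\Delta_F$, so both are $O(\mathcal L)$. Hence $I(x)\ll x+x^\theta\log\Delta_F$.

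All terms of $I$ are nonnegative. For $t\ge2$, each prime with $t/2<N\mathfrak p\le t$ contributes $\gg\log t$ to $I(2t)$. Summing over $t=x/2^j\ge2$ proves the lemma. ∎

**Proposition 7.** *Assume $Z(\theta)$. Let $L/K$ be a Galois extension of number fields, and let $X$ be a finite $\operatorname{Gal}(L/K)$-set with $\nu$ orbits. The number of unramified primes of $K$ of norm $\le x$ whose Frobenius fixes at least $m\ge1$ points of $X$ is*
$$\ll\frac{\nu x+[K:\mathbb Q]\,|X|\,x^\theta\log\operatorname{rd}L}{m\log x},$$
*with an absolute implied constant.*

*Proof.* The orbits correspond to intermediate fields $F_1,\dots,F_\nu$ with $\sum_i[F_i:K]=|X|$. The fixed points of $\operatorname{Frob}_{\mathfrak p}$ correspond to the primes of the $F_i$ of residue degree one over $\mathfrak p$. So each $\mathfrak p$ being counted yields at least $m$ primes of norm $N\mathfrak p$ in these fields. Apply Lemma 6 to each $F_i$, using $\log\Delta_{F_i}\le[F_i:\mathbb Q]\log\operatorname{rd}L$. ∎

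## 3. Prime factors of the first invariant factor

Let $d_p$ be the largest $n$ such that $(\mathbb Z/n)^2$ embeds in $E(\mathbb F_p)$. Then $E(\mathbb F_p)$ is cyclic exactly when $d_p=1$. We have $n\mid d_p$ if and only if $p\nmid n$ and $p$ splits completely in $K_n$. The Weil pairing gives $d_p\mid p-1$. Put $\pi_n(x)=\#\{p\le x:n\mid d_p\}$.

The usual count of pairs $(p,a_p)$ shows that $d_p>y$ for roughly $x^{3/2}/y^2$ primes at most. We gain a factor $y$ by adapting the Elkies–Murty argument for supersingular primes [El]. See [Sc] and [Wa] for related uses of class polynomials.

**Lemma 8.** *For $x\ge2$ and $y\ge1$,*
$$\#\{p\le x:d_p>y\}\ll_E x^{3/2}y^{-3}\log x .$$

*Proof.* Suppose $p\le x$ and $d=d_p>y$. Let $\varpi$ be the Frobenius endomorphism of the reduction $E_p$. Since $\varpi-1$ kills $E_p[d]$ and $p\nmid d$, we have $\varpi-1=d\alpha$ with $\alpha\in\operatorname{End}(E_p)$. The discriminant of $\alpha$ is $(a_p^2-4p)/d^2$. It is negative, of absolute value at most $B:=4x/y^2$. In particular we may assume $B\ge3$.

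By Deuring's lifting theorem [La, Ch. 13, Theorem 14], the pair $(E_p,\alpha)$ over $\overline{\mathbb F}_p$ is the reduction of a pair $(A,\tilde\alpha)$ over a number field. The ring $\operatorname{End}(A)$ contains $\mathbb Z[\tilde\alpha]$, so it is an imaginary quadratic order of discriminant $D$ with $|D|\le B$.

Let $H_D\in\mathbb Z[T]$ be the class polynomial of this order, of degree $h(D)$. Write $j(E)=u/v$ in lowest terms. Since $j(A)$ is a root of $H_D$ and is congruent to $j(E)$ at a place above $p$, the prime $p$ divides
$$I_D=v^{h(D)}H_D(u/v)=\prod_{(a,b,c)}\Big(u-v\,j\Big(\frac{-b+\sqrt D}{2a}\Big)\Big).$$
The product runs over the primitive reduced forms of discriminant $D$. The integer $I_D$ is nonzero because $E$ has no CM.

On the standard fundamental domain, $|j(\tau)|\ll e^{2\pi\operatorname{Im}\tau}$. So the logarithm of the absolute value of each factor is at most $O_E(\sqrt{|D|}/a)$. A reduced form has $|b|\le a\le c$, and hence $3ac\le|D|$. Therefore
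$$\sum_{|D|\le B}\log|I_D|\ll_E\sum_{a\le\sqrt B}(2a+1)\cdot\frac Ba\cdot\frac{\sqrt B}a\ll B^{3/2}\log B .$$
This also bounds the number of primes dividing $\prod_{|D|\le B}I_D$. ∎

Now put
$$y_1=x^{1-\theta}/\log x,\qquad y_2=x^{1/6}\log x .$$
Terms $o(1)$ refer to $x\to\infty$ with $E$, $\theta$ and $z$ fixed.

**Proposition 9.** *Assume $Z(\theta)$, and let $z\ge37$. For all but $(C_0/z+o(1))\pi(x)$ primes $p\le x$, every prime factor of $d_p$ lies in $[2,z]\cup(y_1,y_2]$. The constant $C_0$ is absolute.*

*Proof.* By Lemma 8, only $O_E(x/(\log x)^2)$ primes $p\le x$ have $d_p>y_2$.

For $z<\ell\le y_1$, apply Proposition 7 to $G_\ell$ acting on itself by translation, with $m=|G_\ell|$. By (1), $\operatorname{rd}K_\ell\le\ell^5N$. So for $x\ge N$,
$$\pi_\ell(x)\ll\frac x{|G_\ell|\log x}+x^\theta$$
with an absolute constant. The terms $x^\theta$, summed over primes $\ell\le y_1$, give $O_\theta(x/(\log x)^2)$.

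For $\ell>37$, the group $G_\ell$ is either $\mathrm{GL}_2(\mathbb F_\ell)$ or has index at most 3 in the normalizer of a nonsplit Cartan subgroup. This is due to Serre, Mazur, Bilu–Parent–Rebolledo and Zywina; see [LL, §1]. Thus $|G_\ell|\ge2(\ell^2-1)/3$, and $\sum_{\ell>z}|G_\ell|^{-1}\ll1/z$ with an absolute constant. ∎

## 4. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Take $\theta=31/32$, and fix $z\ge37$. We construct $\gg\pi(x)/\log z$ primes for which $d_p$ has no prime factor in $[2,z]\cup(y_1,y_2]$.

*Step 1: the primes $\ell\le z$.* The group $G_2$ is a nontrivial subgroup of $S_3$, so it has a nontrivial abelian quotient. Hence there is a nontrivial primitive Dirichlet character $\chi$ such that $2\mid d_p$ implies $\chi(p)=1$. Let $q$ be the least common multiple of its conductor and the primes $\ell\le z$. Put
$$U=\{a\in(\mathbb Z/q)^\times:\ a\not\equiv1\ (\mathrm{mod}\ \ell)\text{ for all odd }\ell\le z\},\qquad R=\{a\in U:\chi(a)\ne1\}.$$
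If $p\bmod q\in R$, then $d_p$ has no prime factor $\le z$.

We claim that $|R|\ge|U|/3$. By the Chinese remainder theorem, the mean of $\chi$ on $U$ is a product of local means.

* A trivial component $\chi_\ell$ has mean $1$.
* A nontrivial component with $\ell=2$ or $\ell>z$ has mean $0$.
* For a nontrivial component with $\ell\le z$ odd, the sum over $a\not\equiv1\pmod\ell$ is minus the sum over the subgroup $a\equiv1\pmod\ell$. So the mean is $0$ or $-1/(\ell-2)$.

At least one component is nontrivial. If the total mean is positive, it has at least two negative factors, so it is at most $1/3$. On the other hand, the mean of $\operatorname{Re}\chi$ on $U$ is at least $1-2|R|/|U|$. This proves the claim. Consequently
$$\beta:=\frac{|R|}{\varphi(q)}\ge\frac13\prod_{2<\ell\le z}\Big(1-\frac1{\ell-1}\Big)\gg\frac1{\log z},$$
with an absolute constant.

*Step 2: the primes in $(y_1,y_2]$.* Let $P$ be the product of the primes in $[x^{1/33},x^{1/5})$. For large $x$, this interval contains $(y_1,y_2]$, and $(P,q)=1$. We sift the sequence
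$$\mathcal A=\{p-1:\ p\le x,\ p\bmod q\in R\}$$
by the primes dividing $P$. For $d\mid P$, write the number of its members divisible by $d$ as $\beta\operatorname{Li}(x)/\varphi(d)+r_d$. Since $q$ is fixed, the Bombieri–Vinogradov theorem gives
$$\sum_{d\mid P,\ d\le x^{9/20}}|r_d|=o(\pi(x)).$$

By Mertens' theorem, for $2\le w<w'$,
$$\prod_{\ell\mid P,\ w\le\ell<w'}\Big(1-\frac1{\ell-1}\Big)^{-1}\le\frac{\log w'}{\log w}\Big(1+O\Big(\frac1{\log w}\Big)\Big).$$
This is the hypothesis of the linear sieve [Iw, Theorem 1]. We apply that sieve with level $x^{9/20}$ and sifting limit $x^{1/5}$, so that $s=9/4$. It shows that the number of members of $\mathcal A$ coprime to $P$ is at least
$$\beta\operatorname{Li}(x)\,\big(f(9/4)+o(1)\big)\prod_{\ell\mid P}\Big(1-\frac1{\ell-1}\Big)-o(\pi(x)),$$
where $f(s)=2e^\gamma\log(s-1)/s$ for $2\le s\le4$. Here $f(9/4)>0$, and the product tends to $5/33$. So at least $(c_0/\log z+o(1))\pi(x)$ primes survive, where $c_0>0$ is absolute.

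*Step 3: conclusion.* For a surviving prime, $d_p$ has no prime factor in $[2,z]$ by Step 1, and none in $(y_1,y_2]$ because $d_p\mid p-1$. By Proposition 9,
$$\operatorname{cyc}(x)\ge\Big(\frac{c_0}{\log z}-\frac{C_0}z+o(1)\Big)\pi(x).$$
Taking $z$ to be a sufficiently large absolute constant proves the theorem. ∎

### Proof of Theorem 2

Serre's open image theorem [S1] gives $|G_n|\gg_E n^3$, so the series for $c_E$ converges absolutely.

(a) By Chebotarev's theorem, the primes for which $d_p$ has no prime factor $\le z$ have density $\sum\mu(n)/|G_n|$, summed over $n\mid\prod_{\ell\le z}\ell$. This tends to $c_E$ as $z\to\infty$, which gives the upper bound.

For the lower bound, discard the exceptional primes of Proposition 9. Also discard the primes $p\equiv1\pmod\ell$ with $y_1<\ell\le y_2$. By the theorems of Bombieri–Vinogradov and Mertens, these number at most
$$\sum_{y_1<\ell\le y_2}\pi(x;\ell,1)=\Big(\log\frac1{6(1-\theta)}+o(1)\Big)\pi(x).$$
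The remaining primes have $d_p=1$. Now let $z\to\infty$.

(b) We have $\operatorname{cyc}(x)=\sum_n\mu(n)\pi_n(x)$. Put $y=x^{1/4}$. For $n\le y$, (1) and (2) give
$$\pi_n(x)=\frac{\operatorname{Li}(x)}{|G_n|}+O_E(\sqrt x\log x).$$
Lemma 8 and the divisor bound give
$$\sum_{n>y}\pi_n(x)\le\sum_{p\le x,\ d_p>y}\tau(d_p)\ll_{E,\varepsilon}x^{3/4+\varepsilon}.$$
Finally, $\operatorname{Li}(x)\sum_{n>y}|G_n|^{-1}\ll_E\sqrt x$. Adding these estimates proves (b). ∎

## 5. Primitive points: proof of Theorem 3

Implied constants may depend on $K$, $E$ and $\Gamma$. Put
$$\Gamma_\ell=\{Q\in E(\overline K):\ell Q\in\Gamma\},\qquad L_\ell=K(\Gamma_\ell),\qquad V=\Gamma_\ell/\Gamma .$$
Then $V$ is an $\mathbb F_\ell$-space of dimension $r+2$ containing $E[\ell]$, and Galois acts trivially on $V/E[\ell]\cong\Gamma/\ell\Gamma$. The Galois extension $L_\ell/K$ has degree at most $\ell^{2r+4}$. It is unramified outside $\ell$ and the bad primes, so $\log\operatorname{rd}L_\ell\ll\log\ell$ by (1).

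Let $\mathfrak p\nmid\ell$ be a good prime with Frobenius $\sigma$. The Kummer map
$$E(\mathbb F_{\mathfrak p})/\ell E(\mathbb F_{\mathfrak p})\to E[\ell]/(\sigma-1)E[\ell],\qquad \ell Q\mapsto\sigma Q-Q,$$
is injective. Both groups have order $|E(\mathbb F_{\mathfrak p})[\ell]|$, so it is an isomorphism. The image of $\Gamma$ is $(\sigma-1)V/(\sigma-1)E[\ell]$. Hence
$$\ell\mid i_{\mathfrak p}\iff(\sigma-1)V\ne E[\ell]. \tag{3}$$
In particular, $\delta_z$ exists by Chebotarev's theorem.

It suffices to show that, for large $z$, the primes $\mathfrak p$ for which $i_{\mathfrak p}$ has a prime factor $\ell>z$ have upper density $O(1/z)$. By the hypothesis on $r$, we may choose $\eta$ with
$$\frac2{r+2}<\eta<\frac{1-\theta}2 .$$
Put $y=x^\eta$.

*The range $z<\ell\le y$.* Let $X$ be the set of linear forms on $V$ that are nonzero on $E[\ell]$. Then $|X|=(\ell^2-1)\ell^r$. A form is fixed by $\sigma$ exactly when it vanishes on $(\sigma-1)V$. By (3), if $\ell\mid i_{\mathfrak p}$, then $\sigma$ fixes at least $(\ell-1)\ell^r$ points of $X$.

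For all large $\ell$, Serre [S1] gives $\operatorname{Gal}(K(E[\ell])/K)=\mathrm{GL}_2(\mathbb F_\ell)$, and Bashmakov's theorem (see [Ri]) gives $\operatorname{Gal}(L_\ell/K(E[\ell]))=\operatorname{Hom}(\Gamma,E[\ell])$. The first group is transitive on the nonzero forms on $E[\ell]$. The second is transitive on the extensions to $V$ of each such form. So $X$ is a single orbit, and Proposition 7 gives
$$\#\{N\mathfrak p\le x:\ \ell\mid i_{\mathfrak p}\}\ll\frac x{\ell^{r+1}\log x}+\ell x^\theta .$$
The primes above $\ell$ are absorbed in the last term. The sum over $z<\ell\le y$ is $O(x/(z\log x)+x^{2\eta+\theta})$, and $2\eta+\theta<1$.

*The range $\ell>y$.* Here we follow [GM1]. The reduction of $\Gamma$ has at most $4x/y$ elements. Let $P_1,\dots,P_r$ be a basis of $\Gamma$, and put $H=\lceil(4x/y)^{1/r}\rceil$. By the pigeonhole principle, some nonzero point $\sum n_iP_i$ with $|n_i|\le H$ reduces to zero modulo $\mathfrak p$.

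Each such point has logarithmic height $O(H^2)$, so it reduces to zero at $O(H^2)$ primes. The number of possible $\mathfrak p$ is therefore
$$\ll H^{r+2}\ll x^{(1-\eta)(1+2/r)}.$$
The exponent is less than 1 because $\eta>2/(r+2)$. ∎

## 6. Frobenius fields: proof of Theorem 4

Implied constants may depend on $E$, $k$ and $\theta$. Let $h$ be the class number of $k$. Let $\ell\le x$ be a large prime that splits in $k$, and fix a prime $\lambda\mid\ell$ of $k$. For an ideal $\mathfrak a$ prime to $\ell$, write $\mathfrak a^h=(\gamma)$ and put
$$\psi(\mathfrak a)=(\gamma/\bar\gamma)^{12}\bmod\lambda\ \in\mathbb F_\ell^\times .$$
This is well defined because every unit of $k$ has order dividing 12. It is a character of the ray class group modulo $\ell$. We view it as a character of $\operatorname{Gal}(\bar k/k)$, with $\psi(\operatorname{Frob}_{\mathfrak p})=\psi(\mathfrak p)$.

Let $X$ be the set of pairs $(C,t)$, where $C\subset E[\ell]$ is a line and $t$ is a nonzero element of the one-dimensional space $\operatorname{Hom}(E[\ell]/C,C)^{\otimes12h}$. Then $|X|=\ell^2-1$. Let $\operatorname{Gal}(\bar k/k)$ act by
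$$\sigma(C,t)=(\sigma C,\ \psi(\sigma)^{-1}\sigma t).$$
This action factors through a Galois extension $L/k$ of degree at most $\ell^5$, unramified outside $\ell N$. By (1), $\log\operatorname{rd}L\ll\log\ell$.

*Orbits.* For large $\ell$, the image of $\operatorname{Gal}(\bar k/k)$ on $E[\ell]$ contains the perfect group $\mathrm{SL}_2(\mathbb F_\ell)$. Hence so does the image of $\ker\psi$. This group is transitive on lines. Its element $\operatorname{diag}(u,u^{-1})$, in a basis adapted to $C$, multiplies $t$ by $u^{24h}$. So $X$ has at most $24h$ orbits.

*Fixed points.* Let $p\ne\ell$ be counted by $P_k(x)$, and let $\varpi\in\mathcal O_k$ be a root of $T^2-a_pT+p$. Then $\mathfrak p=(\varpi)$ is a prime of norm $p$, and $\psi(\mathfrak p)=(\varpi/\bar\varpi)^{12h}\bmod\lambda$. The element $\operatorname{Frob}_{\mathfrak p}$ acts by $\varpi\bmod\lambda$ on some line $C$, and by $\bar\varpi\bmod\lambda$ on $E[\ell]/C$. It therefore fixes all $\ell-1$ points $(C,t)$.

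Proposition 7 now gives
$$P_k(x)\ll\frac x{\ell\log x}+\ell x^\theta .$$
Choosing a split prime $\ell\asymp x^{(1-\theta)/2}(\log x)^{-1/2}$ proves the theorem. ∎

## 7. Squarefree traces: proof of Theorem 5

Assume GRH. Implied constants may depend on $E$. By [S1] there is an even integer $M$ such that $G_n=\mathrm{GL}_2(\mathbb Z/n)$ whenever $(n,M)=1$. It suffices to show that, for $z>M$, the primes with $\ell^2\mid a_p$ for some $\ell>z$ have upper density $O(1/z)$.

For $(q,M)=1$, let $X_q$ be the set of invertible trace-zero matrices over $\mathbb Z/q$, modulo multiplication by units. The group $G_q$ acts on it by conjugation. This is a form of Serre's use of Cartan normalizers in [S3]. We claim that
$$|X_q|=q^2,\qquad X_q\text{ has }2^{\omega(q)}\text{ orbits},\qquad \operatorname{Fix}_{X_q}(g)\ge\varphi(q)\ \text{ if }\operatorname{tr}g=0. \tag{4}$$

By the Chinese remainder theorem, we may take $q=\ell^e$. Then $X_q$ consists of the points of a projective plane over $\mathbb Z/q$ whose reduction lies off the smooth conic $\det=0$. This gives $|X_q|=q^2$.

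A matrix $Y$ representing a point of $X_q$ is nonscalar modulo $\ell$, so it is conjugate to its companion matrix. Its orbit is thus determined by $\det Y$ modulo squares, which gives two orbits.

If $\operatorname{tr}g=0$, then $gY+Yg=\operatorname{tr}(gY)I$. So $g$ fixes every point of $X_q$ on the line $\operatorname{tr}(gY)=0$. Modulo $\ell$, this line meets the conic in at most two points. It therefore contains at least $(\ell-1)\ell^{e-1}$ points of $X_q$. This proves (4).

*The range $z<\ell\le x^{1/7}$.* Proposition 7 and (4) give
$$\#\{p\le x:\ \ell^2\mid a_p\}\ll\frac x{\ell^2\log x}+\ell^2\sqrt x .$$
The sum over this range is $O(x/(z\log x)+x^{13/14})$. For large $x$, it includes all primes with $a_p=0$.

*The range $\ell>x^{1/7}$.* We switch to the complementary divisor and sieve for squares. Here $a_p=mw^2$, with $m$ squarefree and $0<|m|\le2x^{3/14}$. Fix $m$, and put $q=|m|/(m,M)$.

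The primes in $(\log x,2\log x]$ have product $x^{1+o(1)}$. So for large $x$ we can choose $J=\lfloor\sqrt{\log x}\rfloor$ of them that do not divide $mM$. Their product $Q$ is $x^{o(1)}$.

Let $\mathcal C$ be the set of $g\in G_Q$ for which $m\operatorname{tr}g$ is a square modulo $Q$. For each prime $t\mid Q$, this allows $(t+1)/2$ traces, each taken by at most $t^3$ matrices. Hence $|\mathcal C|/|G_Q|\le(2/3)^J$ for large $x$.

Let $F_i\subset K_q$ be the fields corresponding to the orbits of $X_q$. Since $G_{qQ}=G_q\times G_Q$, each extension $F_iK_Q/F_i$ has group $G_Q$. Suppose $p\nmid qQ$ and $a_p=mw^2$. By (4), the fields $F_i$ together have at least $\varphi(q)$ primes of norm $p$. Each of these has Frobenius in $\mathcal C$, because $ma_p$ is a square.

Applying (1) and (2) to these extensions, the number of $p\le x$ with $a_p/m$ a square is
$$\ll\frac{2^{\omega(q)}}{\varphi(q)}\Big(\frac23\Big)^J\operatorname{Li}(x)+q\,x^{1/2+o(1)},$$
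uniformly in $m$. Each $q$ arises from $O(1)$ values of $m$, and the sum of $2^{\omega(q)}/\varphi(q)$ over squarefree $q\le x$ is $O((\log x)^2)$. Summing over $m$ gives
$$\ll(\log x)^2(2/3)^J\operatorname{Li}(x)+x^{13/14+o(1)}=o(\pi(x)).$$
This completes the proof. ∎

## References

[ADHT] S. Akhtari, C. David, H. Hahn, L. Thompson, *Distribution of squarefree values of sequences associated with elliptic curves*, Contemp. Math. 606 (2013).

[AGM] A. Akbary, D. Ghioca, V. K. Murty, *Reductions of points on elliptic curves*, Math. Ann. 347 (2010).

[Ba] E. Bach, *Explicit bounds for primality testing and related problems*, Math. Comp. 55 (1990).

[Be] J. Bellaïche, *Théorème de Chebotarev et complexité de Littlewood*, Ann. Sci. ÉNS 49 (2016).

[BFK] A. Bucur, F. Fité, K. S. Kedlaya, *Frobenius sign separation for abelian varieties*, arXiv preprint (2023).

[BMP] I. Borosh, C. J. Moreno, H. Porta, *Elliptic curves over finite fields II*, Math. Comp. 29 (1975).

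[CM] A. C. Cojocaru, M. R. Murty, *Cyclicity of elliptic curves modulo p and elliptic curve analogues of Linnik's problem*, Math. Ann. 330 (2004).

[Co] A. C. Cojocaru, *On the cyclicity of the group of $\mathbb F_p$-rational points of non-CM elliptic curves*, J. Number Theory 96 (2002).

[CPS] E. Chen, P. S. Park, A. Swaminathan, *Elliptic curve variants of the least quadratic nonresidue problem and Linnik's theorem*, Int. J. Number Theory 14 (2018).

[CT] Cureton and Thorner, *A quasi-Riemann hypothesis for Dedekind zeta functions*, preprint, hexagon:2610.00200v2 (2026).

[El] N. Elkies, *Distribution of supersingular primes*, Astérisque 198–200 (1991).

[GM1] R. Gupta, M. R. Murty, *Primitive points on elliptic curves*, Compositio Math. 58 (1986).

[GM2] R. Gupta, M. R. Murty, *Cyclicity and generation of points mod p on elliptic curves*, Invent. Math. 101 (1990).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

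[Iw] H. Iwaniec, *Rosser's sieve*, Acta Arith. 36 (1980).

[La] S. Lang, *Elliptic Functions*, 2nd ed., Springer, 1987.

[Li1] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[Li2] B. Liu, *On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet L-functions*, arXiv:2611.38136.

[LL] S. Le Fourn, P. Lemos, *Residual Galois representations of elliptic curves with image contained in the normaliser of a nonsplit Cartan*, Algebra Number Theory 15 (2021).

[LT1] S. Lang, H. Trotter, *Frobenius Distributions in $\mathrm{GL}_2$-Extensions*, Lecture Notes in Math. 504, 1976.

[LT2] S. Lang, H. Trotter, *Primitive points on elliptic curves*, Bull. AMS 83 (1977).

[MMS] M. R. Murty, V. K. Murty, N. Saradha, *Modular forms and the Chebotarev density theorem*, Amer. J. Math. 110 (1988).

[Mu] M. R. Murty, *On Artin's conjecture*, J. Number Theory 16 (1983).

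[OA] OpenAI, *The Quasi-Riemann Hypothesis: a zero-free half-plane Re s > 7/8*, preprint (2026).

[Ri] K. Ribet, *Kummer theory on extensions of abelian varieties by tori*, Duke Math. J. 46 (1979).

[S1] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).

[S2] J.-P. Serre, *Résumé des cours de 1977–1978*, Annuaire du Collège de France (1978).

[S3] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[Sc] R. Schoof, *The exponents of the groups of points on the reductions of an elliptic curve*, Progr. Math. 89 (1991).

[TZ] J. Thorner, A. Zaman, *A Chebotarev variant of the Brun–Titchmarsh theorem and bounds for the Lang–Trotter conjectures*, IMRN (2018).

[Wa] T. Wang, *Prescribed complex multiplication in reductions of elliptic curves*, arXiv:2608.17639.

[Zy] D. Zywina, *Bounds for the Lang–Trotter conjectures*, arXiv:1508.07682.
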